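# Long and heavy cycles in Eulerian digraphs: a proof of the Bollobás–Scott conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bollobás and Scott conjectured in 1996 that every Eulerian digraph of average out-degree $d$ contains a directed cycle of length $\Omega(d)$. The best known bound in terms of $d$ was of order $\sqrt d$. We prove the conjecture in its stronger, weighted form: every Eulerian digraph on $n$ vertices with total arc weight $W>0$ has a directed cycle of weight at least $W/(9(n-1))$. This is optimal up to the factor $9$. It follows that every Eulerian digraph has a fractional cycle decomposition of total weight at most $9(n-1)$. It also follows that the localized Erdős–Gallai theorems for cycles extend to Eulerian digraphs, up to the same factor.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs. Opposite arcs are allowed and form a cycle of length 2. Paths and cycles are directed and do not repeat vertices. A digraph is *Eulerian* if every vertex has equal in-degree and out-degree; it need not be connected. For a digraph $D=(V,E)$ we write $n=|V|$, $m=|E|$ and $d=m/n$. If $x:E\to\mathbb R$ is a weighting, then $x(H)$ is the total weight of the arcs of a subgraph $H$.

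### 1.1 Background

Erdős and Gallai [6] proved that an $n$-vertex graph with no cycle longer than $k\ge2$ has at most $k(n-1)/2$ edges. Bondy and Fan [5] extended this to weighted graphs. Zhao and Zhang [16] and Adak and Chandran [1] proved localized versions, in which $k$ is replaced by the length of a longest cycle through a given edge or vertex.

Replacing each edge by two opposite arcs turns these results into statements about a special class of Eulerian digraphs. Nothing similar holds for all digraphs, since a transitive tournament has no cycles. Bollobás and Scott conjectured that the Eulerian condition is all that is needed.

**Conjecture** (Bollobás and Scott [4]; see also [3, 8]). *There is a constant $\gamma>0$ such that every Eulerian digraph $D$ with at least one arc has a cycle of length at least $\gamma d$. More generally, for every nonnegative weighting $x$, it has a cycle of weight at least $\gamma\, x(D)/n$.*

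The best previous results were as follows.

* **Cycles.** Huang, Ma, Shapira, Sudakov and Yuster [7] found a cycle of length at least $\sqrt d$. Ai, Gutin, He and Yeo [3] improved this to $\sqrt{2d}-3/2$. Knierim, Larcher, Martinsson and Noever [11] obtained $\Omega(d/\log\Delta)$, where $\Delta$ is the maximum degree, which gives no bound in terms of $d$ alone.
* **Paths.** Knierim, Larcher and Martinsson [10] found a path of length $d/(\log d+1)$. The sharp bound $d$ was obtained in 2026 by the method that proved the Erdős–Sós conjecture. The proof is due to GPT-6 Astra and is presented by Mubayi and Verstraëte [12]; see also Riordan and Scott [14]. Both papers note that the conjecture for cycles remains open.
* **Paths from a given vertex.** It was conjectured in [7] that every vertex of a connected Eulerian digraph starts a path of length $\Omega(d)$, and the question is raised again in [12]. Janzer, Sudakov and Tomon [8] proved the bound $\Omega(d^{1/2+1/40})$.

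### 1.2 Results

We prove the conjecture, and we allow weights of either sign.

**Theorem 1.** *Let $D$ be an Eulerian digraph on $n$ vertices, let $x:E\to\mathbb R$, and let $L\ge0$. If $x(C)\le L$ for every cycle $C$ of $D$, then*
$$x(D)\le 9(n-1)L .$$

Taking $x\equiv1$ gives the long cycle conjecture.

**Corollary 2.** *Every Eulerian digraph with $n$ vertices and $m\ge1$ arcs has a cycle of length at least $\dfrac{m}{9(n-1)}>\dfrac d9$.*

The complete digraph has $m=n(n-1)$, so $9$ cannot be replaced by a constant smaller than $1$.

Bienia and Meyniel, Dean, and Bollobás and Scott also conjectured that every Eulerian digraph decomposes into $O(n)$ cycles (see [11]). We prove the fractional version of this. A *fractional cycle decomposition* assigns a number $\lambda_C\ge0$ to each cycle $C$ so that $\sum_{C\ni e}\lambda_C=1$ for every arc $e$.

**Theorem 3.** *Every Eulerian digraph has a fractional cycle decomposition $\lambda$ such that*
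$$\sum_{C:\,V(C)\subseteq S}\lambda_C\le 9(|S|-1)\qquad\text{for every nonempty }S\subseteq V .$$
*In particular, $\sum_C\lambda_C\le9(n-1)$.*

The localized theorems extend as well.

**Corollary 4.** *Let $D$ be an Eulerian digraph with positive arc weights $x$. Let $c(v)$ and $c(e)$ be the largest weight of a cycle through the vertex $v$ and through the arc $e$, with $c(v)=0$ if $v$ is isolated. Then*
$$x(D)\le 9\Big(\sum_{v\in V}c(v)-\max_{v\in V}c(v)\Big)\qquad\text{and}\qquad\sum_{e\in E}\frac{x(e)}{c(e)}\le 9(n-1).$$

For symmetric digraphs with unit weights, and with $1$ in place of $9$, these are the inequalities of Adak and Chandran [1] and of Zhao and Zhang [16].

**Corollary 5.** *Let $D$ be an Eulerian digraph with at least one arc.*

1. *If $D$ is connected, then every vertex starts a path of length greater than $d/9-1$.*
2. *$D$ decomposes into at most $9n\ln(d+1)+n$ cycles.*
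3. *$D$ has a cycle $C$ with $\sum_{v\in V(C)}1/d^+(v)>1/9$.*

Part 1 proves the conjecture from [7] stated above. Part 2 improves the bound $O(n\log\Delta)$ of [11]; a bound in terms of $d$ of this form was known for decompositions into paths [10]. A bound as in part 3 was proved in [11] for digraphs of minimum degree at least $50\log\Delta$.

### 1.3 Outline

The proof for paths in [12] reveals the vertices in random order and follows the length of a longest path at each vertex. It charges the arcs to the increments of these lengths, and the increments telescope. We use that idea in Section 5. The new difficulty is to ensure that the paths can be closed into cycles.

Fix a root $r$ and two disjoint random sets $A$ and $B$. We would like to reach the start of a path from $r$ through $A$, and to return from its end to $r$ through $B$. These two connections must avoid the path, but they need not avoid each other.

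A random set may fail to connect a vertex to $r$. We therefore label each vertex by how close to $r$ it can be connected through $A$ and through $B$. The key fact (Section 3) is that, in any cycle decomposition, the labels are constant on all but $O(n)$ of the cycles in expectation. On the cycles with constant labels, the paths that we need can be closed (Section 4), and the telescoping argument applies.

## 2. Setting up the proof of Theorem 1

Write $X+u$ for $X\cup\{u\}$ and $X-u$ for $X\setminus\{u\}$. A single vertex counts as a path. We use two standard facts. Every walk from $u$ to $v$ contains a path from $u$ to $v$. The arcs of an Eulerian digraph can be partitioned into cycles, and so each of its components is strongly connected.

If $L=0$, Theorem 1 follows by summing over such a partition. By scaling we may therefore assume $L=1$. We make three further reductions.

* While there is a cycle of negative weight, delete its arcs. This keeps the digraph Eulerian and increases $x(D)$. So we may assume that there are no negative cycles.
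* It suffices to treat each component separately. So we may assume that $D$ is strongly connected. Fix a vertex $r$.
* Let $h(v)$ be the least weight of a path from $r$ to $v$. As there are no negative cycles, $h(w)\le h(v)+x(vw)$ for every arc $vw$. The standard reweighting $x(vw)+h(v)-h(w)$ is therefore nonnegative. It preserves the weight of every cycle, and hence also $x(D)$.

In Sections 3–5 we thus assume:

> $D$ is strongly connected, $x\ge0$, and every cycle has weight at most $1$.

Fix a partition $\mathcal C$ of $E$ into cycles. Let $\rho(v)$ be the distance from $r$ to $v$, and let $\sigma(v)$ be the distance from $v$ to $r$. Both distances count arcs and ignore weights.

## 3. Few cycles are unstable

For $X\subseteq V$ and $v\in V$, define
$$\alpha_X(v)=\min\{\rho(u):\text{ some path from }u\text{ to }v\text{ has all its vertices in }X+v\},$$
$$\beta_X(v)=\min\{\sigma(u):\text{ some path from }v\text{ to }u\text{ has all its vertices in }X+v\}.$$
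The following properties are immediate.

* **(P1)** $0\le\alpha_X(v)\le\rho(v)$ and $0\le\beta_X(v)\le\sigma(v)$.
* **(P2)** $\alpha_X(v)$ does not increase when $X$ grows, and it does not depend on whether $v\in X$.
* **(P3)** If $uv\in E$ and $u\in X$, then $\alpha_X(v)\le\alpha_X(u)$.

Call a cycle $C$ **in-stable for $X$** if $\alpha_X$ is constant on $V(C)$ and
$$\alpha_{X-w}(v)=\alpha_X(v)\quad\text{for every arc }vw\text{ of }C. \tag{1}$$
Call it **out-stable for $X$** if $\beta_X$ is constant on $V(C)$ and
$$\beta_{X-v}(w)=\beta_X(w)\quad\text{for every arc }vw\text{ of }C. \tag{2}$$

**Lemma 6.** *Let $X$ contain each vertex independently with probability $p\in(0,1)$. The expected number of cycles of $\mathcal C$ that are not in-stable for $X$ is at most $(n-1)/p$. The same holds for out-stability.*

*Proof.* Reversing all arcs exchanges the two statements, so we prove the first.

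*Step 1: cycles on which $\alpha_X$ is not constant.* Call an arc $uv$ *rising for $Y$* if $\alpha_Y(u)<\alpha_Y(v)$, and let $R(Y)$ be the number of such arcs. We claim that
$$\mathbb E\,R(X)\le\frac{1-p}{p}\,(n-1). \tag{3}$$

For an arc $uv$, let $F_{uv}$ be the event that $\alpha_{X+u}(v)<\alpha_{X-u}(v)$. This event is independent of whether $u\in X$. Suppose that $uv$ is rising for $X$. Then $u\notin X$ by (P3), and (P2) and (P3) give
$$\alpha_{X+u}(v)\le\alpha_{X+u}(u)=\alpha_X(u)<\alpha_X(v)=\alpha_{X-u}(v).$$
Hence
$$\Pr(uv\text{ is rising for }X)\le(1-p)\Pr(F_{uv}). \tag{4}$$

Now fix $v$ and $X$. Among the paths attaining the minimum in the definition of $\alpha_X(v)$, choose one, $P$, with the fewest arcs. It contains at most one in-neighbour of $v$, since otherwise we could shorten it by going directly from the first such vertex to $v$. If $u\in X$ and $F_{uv}$ holds, then $\alpha_{X-u}(v)>\alpha_X(v)$, so $u$ lies on $P$. Thus at most one in-neighbour $u$ of $v$ satisfies both $u\in X$ and $F_{uv}$. Taking expectations gives
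$$p\sum_{u:\,uv\in E}\Pr(F_{uv})\le1 .$$
By (4), the expected number of rising arcs ending at $v$ is at most $(1-p)/p$. No rising arc ends at $r$, because $\alpha_X(r)=0$. This proves (3).

Every cycle on which $\alpha_X$ is not constant contains a rising arc. The cycles of $\mathcal C$ are arc-disjoint, so at most $R(X)$ of them are of this kind.

*Step 2: cycles on which $\alpha_X$ is constant but (1) fails.* For $Y\subseteq V$ and $C\in\mathcal C$, let $M_Y(C)$ be the set of vertices of $C$ at which $\alpha_Y$ takes its minimum over $V(C)$. Call an arc $vw$ of $C$ *entering for $Y$* if $v\notin M_Y(C)$ and $w\in M_Y(C)$.

The cycle $C$ enters $M_Y(C)$ as often as it leaves it, and every arc on which it leaves is rising for $Y$. So $D$ has at most $R(Y)$ arcs that are entering for $Y$.

Suppose that $\alpha_X$ has the constant value $k$ on $C\in\mathcal C$, and that (1) fails for the arc $vw$ of $C$. Then $w\in X$. By (P2), we have $\alpha_{X-w}\ge k$ on $V(C)$, with $\alpha_{X-w}(w)=k$ and $\alpha_{X-w}(v)>k$. Thus $vw$ is entering for $X-w$. The set $X-w$ is independent of whether $w\in X$, so
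$$\Pr(w\in X,\ vw\text{ is entering for }X-w)=\frac p{1-p}\Pr(w\notin X,\ vw\text{ is entering for }X).$$
Sum this over all arcs and use (3). The expected number of cycles considered in this step is at most $\frac p{1-p}\,\mathbb E R(X)\le n-1$.

The two steps together give the bound $\big(\frac{1-p}p+1\big)(n-1)=(n-1)/p$. ∎

## 4. Paths that can be closed

A *label* is a pair $\ell=(i,j)$ of nonnegative integers. Its *region* is
$$U_\ell=\{u\in V:\ \rho(u)\ge i\text{ and }\sigma(u)\ge j\}.$$

Let $v\in U_\ell$ and $T\subseteq V$. An **$(\ell,T)$-route to $v$** is a path $P$ from $r$ to $v$ with
$$V(P)\cap U_\ell\subseteq T+v .$$
So a route may use vertices outside the region freely. The **tail** of $P$ is its longest final segment with all vertices in $U_\ell$. Define
$$f^\ell_v(T)=\min\Big\{1,\ \max\{x(Q):Q\text{ is the tail of an }(\ell,T)\text{-route to }v\}\Big\},$$
and put $f_v^\ell(T)=0$ if there is no such route.

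The function $f^\ell_v$ takes values in $[0,1]$ and does not decrease when $T$ grows. Also $f^\ell_r\equiv0$ whenever it is defined, since the only path from $r$ to $r$ has no arcs.

Now let $A,B\subseteq V$ be disjoint. Give each vertex the label
$$\ell(v)=(\alpha_A(v),\beta_B(v)).$$
By (P1), $v\in U_{\ell(v)}$. Call a cycle $C\in\mathcal C$ **good** if it is in-stable for $A$ and out-stable for $B$. All vertices of a good cycle have the same label.

**Lemma 7.** *Let $vw$ be an arc of a good cycle with label $\ell$, and let $A\subseteq T\subseteq V\setminus B$. Then*
$$x(vw)\le f^\ell_w(T+v)-f^\ell_v(T-w).$$

*Proof.* Write $\ell=(i,j)$ and $U=U_\ell$. Note that $v,w\in U$.

*A route to $v$ avoiding $w$.* By (1), $\alpha_{A-w}(v)=i$. So there is a vertex $a$ with $\rho(a)=i$ and a path from $a$ to $v$ inside $(A-w)+v$. Precede this path by a shortest path from $r$ to $a$. All vertices of that shortest path except $a$ have $\rho<i$, so they lie outside $U$. The resulting walk therefore contains an $(\ell,T-w)$-route to $v$.

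Among all $(\ell,T-w)$-routes to $v$, choose one, $P$, with the heaviest tail. Since $w\in U$ and $w\notin(T-w)+v$, the vertex $w$ is not on $P$. Appending the arc $vw$ to $P$ thus gives an $(\ell,T+v)$-route to $w$. Its tail $Q$ consists of the tail of $P$ followed by $vw$. Hence
$$x(Q)\ge f^\ell_v(T-w)+x(vw)\qquad\text{and}\qquad V(Q)\subseteq U\cap(T\cup\{v,w\}). \tag{5}$$
Let $z$ be the first vertex of $Q$. Then $z\ne w$.

*Closing $Q$.* By (2), $\beta_{B-v}(w)=j$. So there is a vertex $b$ with $\sigma(b)=j$ and a path from $w$ to $b$ inside $(B-v)+w$. Follow this path by a shortest path from $b$ to $r$. All vertices of that shortest path except $b$ have $\sigma<j$, so they lie outside $U$.

We obtain a walk from $w$ to $r$ whose vertices in $U$ all belong to $(B-v)+w$. The set $B-v$ is disjoint from $T+v$, so by (5) this walk meets $Q$ only in $w$. Continue from $r$ to $z$ along $P$. This part of $P$ meets $Q$ only in $z$.

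The whole walk goes from $w$ to $z$ and avoids the interior vertices of $Q$. It contains a path from $w$ to $z$, which forms a cycle together with $Q$. Weights are nonnegative and cycles have weight at most $1$, so $x(Q)\le1$. Therefore
$$f^\ell_w(T+v)\ge\min\{1,x(Q)\}=x(Q),$$
and the lemma follows from (5). ∎

## 5. Proof of Theorem 1

We continue with disjoint sets $A$ and $B$. For distinct vertices $u,v$, let
$$\ell_u(v)=(\alpha_{A-u}(v),\ \beta_{B-u}(v)).$$
This is the label that $v$ would have if $u$ were in neither $A$ nor $B$. By (P1), $v$ lies in its region. So we can define
$$I_{v,u}(T)=f_v^{\ell_u(v)}(T+u)-f_v^{\ell_u(v)}(T-u)\ \ge 0 .$$
This quantity depends on $A,B,T$ only through $A-u$, $B-u$ and $T-u$.

**Lemma 8.** *If $A\subseteq T\subseteq V\setminus B$, then*
$$\sum_{C\text{ good}}x(C)\le\sum_{v\ne r}\ \sum_{u\ne v}I_{v,u}(T).$$

*Proof.* Let $C$ be a good cycle with label $\ell$. Write $v^-$ and $v^+$ for the predecessor and successor of $v$ on $C$. Sum Lemma 7 over the arcs of $C$ and group the terms by vertex:
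$$x(C)\le\sum_{v\in V(C)}\Big(\big[f_v^\ell(T+v^-)-f_v^\ell(T)\big]+\big[f^\ell_v(T)-f_v^\ell(T-v^+)\big]\Big). \tag{6}$$

Consider the first bracket, with $u=v^-$. It is zero if $u\in T$. If $u\notin T$, then $u\notin A$, so $\alpha_{A-u}(v)=\alpha_A(v)$. Also $\beta_{B-u}(v)=\beta_B(v)$, by (2) applied to the arc $uv$. Thus $\ell_u(v)=\ell$, and the bracket equals $I_{v,u}(T)$.

Consider the second bracket, with $u=v^+$. It is zero if $u\notin T$. If $u\in T$, then $u\notin B$, so $\beta_{B-u}(v)=\beta_B(v)$. Also $\alpha_{A-u}(v)=\alpha_A(v)$, by (1) applied to the arc $vu$. Again $\ell_u(v)=\ell$, and the bracket equals $I_{v,u}(T)$.

Now sum (6) over all good cycles, and fix an ordered pair $(v,u)$. If $u\notin T$, the term $I_{v,u}(T)$ can arise only as a first bracket, from the cycle containing the arc $uv$. If $u\in T$, it can arise only as a second bracket, from the cycle containing the arc $vu$. There are no parallel arcs, so in either case it arises at most once. All these terms are nonnegative, and those with $v=r$ are zero. ∎

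We now choose $A$ and $B$ at random. Let $\tau(u)$, for $u\in V$, be independent and uniform on $[0,3]$. Almost surely these values are distinct. Put
$$T_t=\{u:\tau(u)\le t\},\qquad A=T_1,\qquad B=V\setminus T_2 .$$

**Cycles that are not good.** Each of the sets $A$ and $B$ contains every vertex independently with probability $1/3$. By Lemma 6, the expected number of cycles of $\mathcal C$ that are not good is at most $6(n-1)$. Each has weight at most $1$, so
$$\mathbb E\sum_{C\in\mathcal C\text{ not good}}x(C)\le6(n-1). \tag{7}$$

**Good cycles.** Lemma 8 applies to $T=T_t$ for every $t\in[1,2]$, and its left side does not depend on $t$. Integrating over $t$ and taking expectations gives
$$\mathbb E\sum_{C\text{ good}}x(C)\le\sum_{v\ne r}\ \sum_{u\ne v}\int_1^2\mathbb E\,I_{v,u}(T_t)\,dt . \tag{8}$$

The random function $t\mapsto I_{v,u}(T_t)$ is determined by the values $\tau(z)$ with $z\ne u$. The variable $\tau(u)$ is independent of these and has density $1/3$. Therefore
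$$\int_1^2\mathbb E\,I_{v,u}(T_t)\,dt=3\,\mathbb E\Big[\mathbf 1_{\{1<\tau(u)\le2\}}\ I_{v,u}(T_{\tau(u)})\Big]. \tag{9}$$

Fix $v$ and an outcome of $\tau$. If $u\ne v$ and $1<\tau(u)\le2$, then $u\notin A\cup B$. Hence $\ell_u(v)=\ell(v)$, and
$$I_{v,u}(T_{\tau(u)})=f_v^{\ell(v)}(T_{\tau(u)})-f_v^{\ell(v)}(T_{\tau(u)}-u).$$
This is the jump at time $\tau(u)$ of the function $t\mapsto f_v^{\ell(v)}(T_t)$. That function is the same for all such $u$. It is nondecreasing and takes values in $[0,1]$, so its jumps sum to at most $1$.

Consequently the sum of (9) over all $u\ne v$ is at most $3$, and (8) gives
$$\mathbb E\sum_{C\text{ good}}x(C)\le3(n-1). \tag{10}$$

Since $x(D)=\sum_{C\in\mathcal C}x(C)$, adding (7) and (10) yields $x(D)\le9(n-1)$. This proves Theorem 1. ∎

## 6. Consequences

**Proof of Theorem 3.** Let $\lambda$ be a fractional cycle decomposition that minimizes $\sum_C\lambda_C$. This linear program is feasible because $D$ is Eulerian. Its dual is
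$$\max\{x(D):\ x\in\mathbb R^E,\ x(C)\le1\text{ for every cycle }C\}.$$
By Theorem 1 and linear programming duality, $\sum_C\lambda_C\le9(n-1)$.

Now let $S\subseteq V$ be nonempty. For each arc $e$ of $D[S]$, put
$$y(e)=\sum_{C\ni e,\ V(C)\subseteq S}\lambda_C .$$
Then $y$ is a circulation on $D[S]$ with $0\le y\le1$. The incidence matrix of a digraph is totally unimodular, so the polytope of such circulations has integral vertices (see [15]). Hence $y$ is a convex combination of indicator vectors of Eulerian digraphs $H\subseteq D[S]$ with vertex set $S$.

By the first paragraph, each such $H$ has a fractional cycle decomposition of total weight at most $9(|S|-1)$. Taking the same convex combination of these, we write $y$ as a nonnegative combination of cycles of $D[S]$ whose coefficients sum to at most $9(|S|-1)$. Use these coefficients in place of the values of $\lambda$ on the cycles of $D[S]$. The result is another fractional cycle decomposition of $D$. By the minimality of $\lambda$,
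$$\sum_{C:\,V(C)\subseteq S}\lambda_C\le9(|S|-1).\qquad∎$$

**Proof of Corollary 4.** Take $\lambda$ from Theorem 3 and let $c^*=\max_vc(v)$. For $0\le s<c^*$, the set $S_s=\{v:c(v)>s\}$ is nonempty and contains the vertices of every cycle of weight greater than $s$. Hence
$$x(D)=\sum_C\lambda_C\,x(C)=\int_0^{c^*}\sum_{C:\,x(C)>s}\lambda_C\,ds\le9\int_0^{c^*}(|S_s|-1)\,ds=9\Big(\sum_vc(v)-c^*\Big).$$

For the second inequality we use the normalization of Li and Ning, in the weighted form given in [2]. Put $x'(e)=x(e)/c(e)$. Every arc $e$ of a cycle $C$ has $c(e)\ge x(C)$, so $x'(C)\le1$. Now apply Theorem 1 to $x'$. ∎

**Proof of Corollary 5.**

1. By Corollary 2 there is a cycle $C$ of length greater than $d/9$. As $D$ is strongly connected, we can take a shortest path from the given vertex to $V(C)$ and then follow all but one of the arcs of $C$.

2. Repeatedly delete the arcs of a longest cycle. The digraph stays Eulerian, so by Corollary 2 each step multiplies the number of arcs by at most $1-1/(9n)$. After at most $\lceil9n\ln(d+1)\rceil$ steps, at most $m/(d+1)<n$ arcs remain. They split into at most $(n-1)/2$ cycles. The total number of cycles is at most $9n\ln(d+1)+n$.

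3. Delete the isolated vertices, and let $n'$ be the number of vertices left. Give each arc $vw$ the weight $1/d^+(v)$. The total weight is $n'$, so by Theorem 1 some cycle has weight at least $n'/(9(n'-1))>1/9$. ∎

## 7. Open problems

We do not know whether Theorem 1 holds with $1$ in place of $9$. By the arguments of Section 6, that would give an exact common generalization of the cycle inequalities in [1, 5, 6, 16].

The conjecture that every Eulerian digraph has an integral decomposition into $O(n)$ cycles also remains open. Its undirected analogue was proved recently [9, 13]. Theorem 3 shows that there is no fractional obstruction to the directed conjecture.

## References

[1] R. Adak and L. S. Chandran, Vertex-based localization of Erdős–Gallai theorems for paths and cycles, arXiv:2504.01501.

[2] J. Ai, B. Chen, M. Chen and T. Zhao, A weighted cycle-localization inequality, arXiv:2603.18536.

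[3] J. Ai, G. Gutin, F. He and A. Yeo, Note on long directed cycles in Eulerian digraphs, arXiv:2510.26426.

[4] B. Bollobás and A. Scott, A proof of a conjecture of Bondy concerning paths in weighted digraphs, *J. Combin. Theory Ser. B* 66 (1996), 283–292.

[5] J. A. Bondy and G. Fan, Cycles in weighted graphs, *Combinatorica* 11 (1991), 191–205.

[6] P. Erdős and T. Gallai, On maximal paths and circuits of graphs, *Acta Math. Acad. Sci. Hungar.* 10 (1959), 337–356.

[7] H. Huang, J. Ma, A. Shapira, B. Sudakov and R. Yuster, Large feedback arc sets, high minimum degree subgraphs, and long cycles in Eulerian digraphs, *Combin. Probab. Comput.* 22 (2013); arXiv:1202.2602.

[8] O. Janzer, B. Sudakov and I. Tomon, Long directed paths in Eulerian digraphs, arXiv:2101.11601.

[9] J. Kim, A proof of the Erdős–Gallai cycle decomposition conjecture, arXiv:2610.07840.

[10] C. Knierim, M. Larcher and A. Martinsson, Note on long paths in Eulerian digraphs, arXiv:2103.05330.

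[11] C. Knierim, M. Larcher, A. Martinsson and A. Noever, Long cycles, heavy cycles and cycle decompositions in digraphs, arXiv:1911.07778.

[12] D. Mubayi and J. Verstraëte, Erdős–Sós for digraphs, arXiv:2609.10987.

[13] OpenAI, A linear cycle-and-edge decomposition of every graph, preprint, September 2026, github.com/openai/math.

[14] O. Riordan and A. Scott, A short proof of the Erdős–Sós conjecture, arXiv:2609.15893.

[15] A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.

[16] K. Zhao and X.-D. Zhang, A localized approach for Turán number of long cycles, *J. Graph Theory*, doi:10.1002/jgt.23191.
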